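\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}

\title{Coverings and hyperbolic cobordism of flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed flat $d$-manifolds modulo the relation that the cusp sections of a finite-volume hyperbolic $(d+1)$-manifold add up to zero. For every $d\ge2$ we show that the resulting group has exponent at most $2$, and that a covering of degree $k$ multiplies the class by $k$. Hence every flat manifold is hyperbolically cobordant to a cover whose holonomy is a $2$-group, and all but finitely many flat manifolds with any given holonomy group are null-cobordant.
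\end{abstract}

\maketitle

\section{Introduction}

A closed flat manifold \emph{bounds geometrically} if it is diffeomorphic to the section of the only cusp of a complete, finite-volume hyperbolic manifold. Every flat manifold bounds topologically \cite{HR} (see \cite{HH} for the almost flat case), and Farrell and Zdravkovska conjectured that every flat manifold bounds geometrically \cite{FZ}. Long and Reid disproved this for orientable hyperbolic manifolds: the $\eta$-invariants of the cusp sections must add up to an integer, which rules out the $\frac13$-twist and the $\frac16$-twist flat $3$-manifolds \cite{LR}. Without the orientability assumption, we know of neither a counterexample nor an obstruction in the literature.

The \emph{type} of a cusp is the diffeomorphism class of its section. In dimension four there are $1$-cusped manifolds of toric type \cite{KM} and of $\frac12$-twist type \cite{KS}. Moreover, every flat $3$-manifold is the type of all the cusps of a cusp-transitive $4$-manifold, by work of Rizzi \cite{Ri} and Chen and Rizzi \cite{CR}. These constructions rely on special low-dimensional polytopes. In arbitrary dimension one can prescribe the type of one cusp \cite{LR2,McR,MS}, but these methods do not control the remaining ones. For arithmetic manifolds of dimension at least $30$, such further cusps are always present \cite{St}.

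In this paper we keep track of all the cusps at once, in every dimension and for every holonomy group. Fix $d\ge2$, and let $\cF_d$ be the free abelian group on the diffeomorphism classes of closed connected flat $d$-manifolds. It has finite rank by Bieberbach's theorems. Our hyperbolic manifolds are complete and of finite volume, but possibly disconnected or non-orientable. For such an $M$ of dimension $d+1$, let $\partial M\in\cF_d$ be the sum of the types of its cusps. The \emph{hyperbolic cobordism group} of flat $d$-manifolds is
$$\Omega_d=\cF_d/\langle\,\partial M \mid M \text{ a hyperbolic $(d+1)$-manifold}\,\rangle .$$
Thus $[B]=0$ in $\Omega_d$ if and only if there are hyperbolic manifolds $M_+$ and $M_-$ such that the cusp types of $M_+$ are those of $M_-$ together with exactly one copy of $B$. We then say that $B$ is \emph{null-cobordant}. This holds if $B$ bounds geometrically. It fails precisely when $B$ is obstructed by some invariant which, like that of Long and Reid, is additive over the cusps. We prove:

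\begin{thm}\label{thm:main}
Let $d\ge2$, and let $B'\to B$ be a covering of degree $k$ between closed flat $d$-manifolds. Then in $\Omega_d$ we have
$$2[B]=0\qquad\text{and}\qquad [B']=k[B].$$
\end{thm}

The oriented analogue is false, since the $\frac13$-twist manifold is a double cover of the $\frac16$-twist manifold and has non-integral $\eta$-invariant. In the next statement, $n(S)$ denotes the Vasquez invariant of a finite group $S$ \cite{Va}, recalled in Section \ref{sec:end}.

\begin{cor}\label{cor:main}
Let $B$ be a closed flat $d$-manifold, and let $S$ be a Sylow $2$-subgroup of its holonomy group. Then $B$ has the same class in $\Omega_d$ as its cover with holonomy $S$. Moreover, $B$ is null-cobordant in each of the following cases:
\begin{enumerate}
\item $B$ covers some flat manifold with even degree;
\item $S$ is trivial, cyclic or generalized quaternion;
\item $d>n(S)$.
\end{enumerate}
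In particular, for every finite group $H$, all but finitely many flat manifolds with holonomy $H$ are null-cobordant.
\end{cor}

These results fall short of the conjecture of Farrell and Zdravkovska in two respects. First, we do not remove the cusps that $M_+$ and $M_-$ have in common, so we produce no $1$-cusped manifold. Second, we do not show that $\Omega_d=0$. We only show that it is generated by the manifolds whose holonomy is a $2$-group and which have no free isometric involution, such as the Hantzsche--Wendt manifold.

The proof has two parts. In the first we start from an arithmetic manifold with a cusp of type $B$, and show that this cusp can be told apart from all the others in a finite quotient of the fundamental group. An idempotent of the Burnside ring then gives a formal combination of finite covers which is zero over every other cusp. This reduces the theorem, one prime $p$ at a time, to holonomy $p$-groups. Induction of this kind goes back to Dress \cite{Dr}, and was applied to flat manifolds in another context by Farrell and Hsiang \cite{FH}. Our separation statement is a variant of the profinite malnormality of peripheral subgroups used by Wilton and Zalesskii \cite{WZ}.

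In the second part we tile a flat manifold $B$ with $p$-group holonomy by parallelepipeds, and replace each of them with a hyperbolic manifold with corners. The latter is cut out of a congruence manifold, in the spirit of Millson \cite{Mi} and of Charney and Davis \cite{CD}. The gluing is a variant of Davis' basic construction \cite{Da}, which is also the tool of \cite{Ri}. We get two cusps of type $B$, and many others whose types we cannot identify. However, subdividing the tiles makes the multiplicities of these types divisible by any given integer, and this is enough.

The two gaps mentioned above leave the following questions.

\begin{quest}
Is $\Omega_d=0$ for every $d$?
\end{quest}

\begin{quest}
Does every null-cobordant flat manifold bound geometrically?
\end{quest}

Section \ref{sec:covers} contains the reduction to $p$-groups. We build the hyperbolic tiles in Section \ref{sec:tiles}, and in Section \ref{sec:manifolds} we glue them and conclude.

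\section{Relations among cusps from finite covers}\label{sec:covers}

The goal of this section is Proposition \ref{prop:dress}, which expresses a flat manifold through covers associated with $p$-groups.

Throughout the paper, $L$ is a lattice with an integral bilinear form of signature $(d+1,1)$, and $\Or^+(L)$ is its group of automorphisms preserving $\Hy^{d+1}$. For a spacelike vector $v$ we denote by $v^\perp$ the corresponding hyperplane. If $v^\perp$ and $w^\perp$ meet in $\Hy^{d+1}$ or at infinity, then $(v,w)^2\le(v,v)(w,w)$. Vectors of fixed norm in a lattice define a locally finite family of hyperplanes, and a small horoball at a parabolic point meets only those which pass through that point.

\subsection{Separating two cusps}

Let $\Gamma<\Or^+(L)$ be torsion-free and of finite index. We need two known facts.
\begin{itemize}
\item[(S1)] Every geometrically finite subgroup of $\Gamma$ is closed in the profinite topology \cite{BHW}; see also \cite[Theorem 6.2]{KRS}.
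\item[(S2)] Every product $K_1\cdots K_s$ of geometrically finite subgroups of $\Gamma$ is closed in the profinite topology.
\end{itemize}
The second follows from the first by \cite[Theorem 1.8]{MM}. That theorem concerns a finitely generated relatively hyperbolic group whose peripheral subgroups are product separable, as finitely generated virtually abelian groups are. It says that if the finitely generated relatively quasiconvex subgroups are closed, then so are their finite products. In $\Gamma$, relatively quasiconvex means geometrically finite \cite{Hr}.

Let $\xi,\xi'\in L$ be primitive isotropic vectors representing distinct cusps of $\Hy^{d+1}/\Gamma$. Let $P,P'$ be their stabilizers, and let $T<P$ be the subgroup of translations. Given a spacelike $v\in L$ orthogonal to $\xi$, the formula $tv=v+\ell_v(t)\xi$ defines a non-zero homomorphism $\ell_v\colon T\to\Z$. These homomorphisms span $\mathrm{Hom}(T,\Q)$. We write $D_\infty=\langle s_1,s_2\mid s_1^2,s_2^2\rangle$, and identify $\langle s_1s_2\rangle$ with $\Z$.

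\begin{lemma}\label{lem:dihedral}
For each such $v$ there are a finite-index normal subgroup $\Delta\lhd\Gamma$ and a homomorphism $\psi\colon\Delta\to D_\infty$ such that:
\begin{enumerate}
\item $\psi(\Delta\cap\gamma P'\gamma^{-1})$ is finite for all $\gamma\in\Gamma$;
\item on $\Delta\cap T$, the map $\psi$ takes values in $\Z$ and is a non-zero multiple of $\ell_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick $t_0\in T$ with $b=\ell_v(t_0)>0$, and set $v_1=v$ and $v_2=t_0v=v+b\xi$. The only common ideal point of $v_1^\perp$ and $v_2^\perp$ is $\xi$. The stabilizer $K_i<\Gamma$ of $v_i^\perp$ acts on it as an arithmetic lattice. So it is geometrically finite, and it has finitely many orbits on the points of $\Gamma\xi'$ lying on $v_i^\perp$. The set of $\gamma\in\Gamma$ such that $v_1^\perp$ and $\gamma v_2^\perp$ share a point of $\Gamma\xi'$ is therefore a finite union of sets of the form $K_1g_1P'g_2^{-1}K_2$. It is closed by (S2), and it does not contain $1$. Choose a finite-index normal subgroup $\Delta$ which avoids it, and whose elements are congruent to the identity modulo an integer $m>\max\{2(v,v),b\}$.

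The orbits $\Delta v_1$ and $\Delta v_2$ are disjoint, because $v_1\not\equiv v_2$ modulo $m$. Any two vectors $w,w'$ in their union satisfy $(w,w')\equiv(v,v)$ modulo $m$. If their hyperplanes meet, possibly at infinity, this forces $(w,w')=(v,v)$, so $w-w'$ has norm zero. Distinct vectors thus give disjoint hyperplanes. Label by $s_i$ the hyperplanes coming from $\Delta v_i$. Fix a generic point $x_0$ in a small horoball at $\xi$, and let $\psi(\delta)$ be the product of the labels crossed by a path from $x_0$ to $\delta x_0$. This is a homomorphism.

By the choice of $\Delta$, all the hyperplanes through a given point of $\Gamma\xi'$ have the same label. Hence $\psi$ sends the stabilizer of that point into a conjugate of $\langle s_1\rangle$ or $\langle s_2\rangle$, which proves (1).

If $w\in\Delta v_1$ is orthogonal to $\xi$, then $w-v$ has norm zero and is orthogonal to $\xi$, so $w=v+a\xi$ with $a\in m\Z$. Let $I\subset m\Z$ be the set of the values $a$ that occur. By normality $\Delta v_2=t_0\Delta v_1$, so the corresponding set for $\Delta v_2$ is $I+b$. Since $0<b<m$, the two labels alternate along the parallel hyperplanes through $\xi$. An element $t\in\Delta\cap T$ preserves the periodic set $I$ and shifts it by $\ell_v(t)$. This proves (2).
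\end{proof}

\begin{prop}\label{prop:separate}
Let $\rho\colon\Gamma\to G$ be a homomorphism to a finite group. Then $\rho$ factors through a finite quotient $\overline\Gamma$ in which no element $x\in\overline P$ with $\rho(x)\ne1$ is conjugate to an element of $\overline{P'}$. Here the bar denotes the image in $\overline\Gamma$.
\end{prop}

\begin{proof}
Suppose not. The pairs $(x,g)$ with $x\in\overline P$, $\rho(x)\ne1$ and $gxg^{-1}\in\overline{P'}$ then form an inverse system of non-empty finite sets. Writing a hat for the closure in the profinite completion $\widehat\Gamma$, we obtain $1\ne x\in\widehat P$ and $g\in\widehat\Gamma$ with $gxg^{-1}\in\widehat{P'}$.

By (S1), applied to the finite-index subgroups of $P$, the group $\widehat P$ is the profinite completion of $P$. In particular $\widehat T=T\otimes\widehat\Z$ is torsion-free. So is $\widehat P=\widehat T P$. Indeed, suppose that $t\gamma$ has prime order $q$, with $t\in\widehat T$ and $\gamma\in P$. The linear part $h$ of $\gamma$ has order $q$, and $\gamma^q\in T\cap\nu\widehat T=\nu T$, where $\nu=1+h+\dots+h^{q-1}$. Then $t'\gamma\in P$ has order $q$ for some $t'\in T$, which is impossible.

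A power of $x$ is therefore a non-trivial element of $\widehat T$, and some $\ell_v$ does not vanish on it. Take $\Delta$ and $\psi$ from Lemma \ref{lem:dihedral}, and extend $\psi$ to the profinite completions. A further power $z$ of $x$ lies in the closure of $\Delta\cap T$, and $\psi(z)$ has infinite order by (2). Write $g=\gamma\delta$ with $\gamma\in\Gamma$ and $\delta\in\widehat\Delta$. Then $\delta z\delta^{-1}$ lies in the closure of $\Delta\cap\gamma^{-1}P'\gamma$, so $\psi(z)$ has finite order by (1). This is a contradiction.
\end{proof}

\subsection{Formal combinations of covers}

Fix a prime $p$ and a finite group $G$. We denote by $\cA(G)$ the Burnside ring of finite $G$-sets, with coefficients in the localization $\Z_{(p)}$. The \emph{mark} of a $G$-set at a subgroup $J$ is its number of $J$-fixed points. Marks extend to ring homomorphisms on $\cA(G)$, and an element is determined by its marks. Let $O^p(J)$ be the smallest normal subgroup of $J$ whose quotient is a $p$-group. We use Dress' theorem \cite{Dr,Yo}: for every $K\le G$ with $O^p(K)=K$ there is an element of $\cA(G)$ whose mark at $J$ is $1$ if $O^p(J)$ is conjugate to $K$, and $0$ otherwise.

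If $B$ is a flat manifold and $Z$ is a finite $\pi_1(B)$-set, let $B_Z\in\cF_d$ be the sum of the components of the associated cover. We extend this notation linearly in $Z$.

\begin{prop}\label{prop:dress}
Let $B$ be a closed flat $d$-manifold, $G$ a finite quotient of $\pi_1(B)$, and $Z$ a finite $G$-set. There are $a_Q\in\Z_{(p)}$, indexed by the conjugacy classes of $p$-subgroups $Q\le G$, such that
$$[B_Z]=\sum_Q a_Q[B_{G/Q}]\ \text{ in }\ \Omega_d\otimes\Z_{(p)},\qquad\text{and}\qquad |Z|=\sum_Q a_Q[G:Q].$$
\end{prop}

\begin{proof}
By \cite{LR2,McR} there are a lattice $L$ and a torsion-free $\Gamma<\Or^+(L)$ of finite index such that $M=\Hy^{d+1}/\Gamma$ has a cusp of type $B$. Let $P=\pi_1(B)$ be its group. By (S1), there is a finite-index normal subgroup $\Gamma_1\lhd\Gamma$ such that $\Gamma_1\cap P$ lies in the kernel of $P\to G$. Replacing $\Gamma$ with $P\Gamma_1$, we may assume that $P\to G$ extends to $\rho\colon\Gamma\to G$.

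Let $B_1,\dots,B_s$ be the sections of the other cusps of $M$, with groups $P_1,\dots,P_s$. Choose a finite quotient $\overline\Gamma$ satisfying Proposition \ref{prop:separate} for all the pairs $(P,P_j)$. A finite $\overline\Gamma$-set $Y$ defines a cover of $M$, whose cusps give the relation
\begin{equation}\label{eq:cusps}
[B_Y]+[(B_1)_Y]+\dots+[(B_s)_Y]=0 .
\end{equation}
By linearity, this holds in $\Omega_d\otimes\Z_{(p)}$ for all $Y\in\cA(\overline\Gamma)$.

By Dress' theorem there is $y\in\cA(\overline\Gamma)$ whose mark at $J$ is $1$ if $O^p(J)$ is conjugate into $\overline P$ and $\rho(O^p(J))\ne1$, and is $0$ otherwise. There is also $e\in\cA(G)$ whose mark is $1$ at the $p$-subgroups and $0$ elsewhere. The restriction of $y$ to each $\overline{P_j}$ is zero, by the choice of $\overline\Gamma$. Since $\rho(O^p(J))=O^p(\rho(J))$, the restriction of $y$ to $\overline P$ is the pull-back of $1-e$. Applying \eqref{eq:cusps} to $Y=y\cdot\rho^*Z$, we get $[B_Z]=[B_{eZ}]$.

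Now write $eZ=\sum a_J\,G/J$. If $J$ is maximal with $a_J\ne0$, then the mark of $eZ$ at $J$ is non-zero, so $J$ is a $p$-group. Hence only $p$-subgroups occur in the sum. Taking marks at the trivial subgroup gives the formula for $|Z|$.
\end{proof}

\begin{rem}
If $B$ is orientable, we can take $M$ orientable. So Proposition \ref{prop:dress} also holds in the analogous group defined with oriented flat and hyperbolic manifolds.
\end{rem}

\section{The tiles}\label{sec:tiles}

In Section \ref{sec:euclid} we tile the flat manifolds with $p$-group holonomy by copies of a parallelepiped $\Pi$. In Sections \ref{sec:arith} and \ref{sec:hyptile} we build the hyperbolic manifolds with corners that will replace $\Pi$.

\subsection{The parallelepiped $\Pi$}\label{sec:euclid}

For a prime $q$, let $V_q=\R^q/\R(1,\dots,1)$. The images $e_1,\dots,e_{q-1}$ of the first standard vectors form a basis. We give $V_q$ the inner product $(e_i,e_j)=2(q\delta_{ij}-1)$, which is invariant under the symmetric group $\mathfrak S_q$.

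Fix a prime $p$, write $d=r(p-1)+s$ with $0\le s<p-1$, and consider the orthogonal sum $V=V_p^{\,r}\oplus V_2^{\,s}$. We call its summands \emph{blocks}. Number all the basis vectors $e_1,\dots,e_d$. They span an even lattice $\Lambda$, and the dual basis $f_1,\dots,f_d$ spans the dual lattice $\Lambda^*$. We use the coordinates $y_i=(y,f_i)$ on $V$, and set
$$\Pi=\{y\in V\mid 0\le y_i\le1 \text{ for all } i\}.$$

Let $W$ be generated by the reflections in the hyperplanes $y_i\in\Z$, and $y_i-y_j\in\Z$ for $i\ne j$ in the same block. It is a product of affine Weyl groups of type $\widetilde A_{q-1}$. Let $\cC=W\rtimes\mathfrak S_r$, where $\mathfrak S_r$ permutes the first $r$ blocks. The parallelepiped $\Pi$ is the union of the images of one alcove under the permutations of the coordinates inside each block. Therefore the $\cC$-translates of $\Pi$ tile $V$, and the stabilizer $\Sigma<\cC$ of $\Pi$ is generated by these permutations and $\mathfrak S_r$. In particular $\Sigma$ permutes $e_1,\dots,e_d$. When $p=2$, this is the tiling by cubes.

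For $y\in\Pi$, let $\varphi(y)$ be the face containing $y$ in its relative interior. For a face $\varphi$, let $W_\varphi<W$ be its pointwise stabilizer.

\begin{lemma}\label{lem:tiling}
The following hold.
\begin{enumerate}
\item Every closed flat $d$-manifold whose holonomy is a $p$-group is diffeomorphic to $V/\pi$, for a torsion-free $\pi<\cC$ of finite index.
\item For $g,g'\in\cC$ and $y,y'\in\Pi$, we have $gy=g'y'$ if and only if $(g',y')=(gwa,a^{-1}y)$ for some $w\in W_{\varphi(y)}$ and $a\in\Sigma$.
\item The group $W_\varphi\cap\Sigma$ is generated by the transpositions $(i\,j)$, with $i,j$ in the same block, such that $y_i=y_j=0$ on $\varphi$ or $y_i=y_j=1$ on $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every finite $p$-subgroup of $\mathrm{GL}_d(\Q)$ is conjugate into $\mathfrak S_p\wr\mathfrak S_r$, acting on the rational points of $V_p^{\,r}$ and trivially on the remaining $s$ coordinates \cite[Lecture I]{Se}. So the fundamental group acts on $V$ with linear parts in this group and with rational translation parts. After conjugating by a dilation, the translation parts lie in the translation lattice of $W$.

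(2) A generic point of $\varphi$ has stabilizer $W_\varphi$ in $W$, and this group is transitive on the alcoves containing the point. So the $W_\varphi$-translates of $\Pi$ cover a neighbourhood of it. Along the relative interior of $\varphi$, the tile $\Pi$ is locally the product of $\varphi$ with its normal cone, and $W_\varphi$ acts on the normal factor. Hence these translates cover a neighbourhood of the whole relative interior, and no other tile meets it. If $gy=g'y'$, the tile $g^{-1}g'\Pi$ contains $y$. So $g^{-1}g'=wa$ as required, and then $y'=a^{-1}y$. The converse is clear.

(3) The elements of $W\cap\Sigma$ permute the coordinates inside each block. Such an element fixes $\varphi$ pointwise exactly when it only permutes coordinates that are constant and equal on $\varphi$.
\end{proof}

\subsection{The arithmetic manifold $N$}\label{sec:arith}

Let $U=\Z\xi\oplus\Z\eta$, with $(\xi,\xi)=(\eta,\eta)=0$ and $(\xi,\eta)=-1$. From now on $L=\Lambda\oplus U$, so that $L^*=\Lambda^*\oplus U$. We take $\Hy^{d+1}$ in the cone containing $\xi+\eta$. Fix an even integer $m\ge4$ with $m>2(f_i,f_i)$ for all $i$, and define
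$$\Gamma^\sharp=\{\gamma\in\Or^+(L)\mid \gamma f_i\in f_i+mL \text{ for all } i\},\qquad
\Gamma=\{\gamma\in\Gamma^\sharp\mid\gamma\equiv1 \bmod 2L\}.$$
Both have finite index in $\Or^+(L)$. Let $\iota\in\Gamma^\sharp$ be the involution that exchanges $\xi$ and $\eta$ and fixes $\Lambda$. We let $\Sigma$ act on $L$, trivially on $U$. It normalizes $\Gamma$ and commutes with $\iota$.

\begin{lemma}\label{lem:torsion}
We have $\Gamma^\sharp=\Gamma\sqcup\Gamma\iota$, and $\Gamma$ is torsion-free.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma^\sharp$. It is the identity on $\Lambda$ modulo $mL$. For $u\in U$ we have $(\gamma u,f_i)=(u,\gamma^{-1}f_i)\in m\Z$, so $\gamma U\subset U+m\Lambda$. Thus $\gamma$ acts on $U/2U$, and it preserves the quadratic form $(u,u)/2$ modulo $2$. The non-zero isotropic vectors of this form are $\xi$ and $\eta$, and the first claim follows.

Suppose that $\gamma\in\Gamma$ has prime order. Since $\gamma\equiv1$ modulo $2$, it is an involution, and $L=L_+\oplus L_-$ is the orthogonal sum of its eigenlattices. As $\gamma$ fixes a point of $\Hy^{d+1}$, the even lattice $L_-$ is positive definite. The projection $\frac12(1-\gamma)$ sends each $f_i$ into $\frac m2L_-$. So it sends $L^*$ into $L_-$, which means that $L_-$ is unimodular. Moreover, $L_-$ is generated modulo $\frac m2L_-$ by the projections of $\xi$ and $\eta$, so its rank is at most $2$. The rank of an even, definite, unimodular lattice is divisible by $8$. Hence $L_-=0$, a contradiction.
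\end{proof}

We set $N=\Hy^{d+1}/\Gamma$, and consider the $\Gamma^\sharp$-invariant sets of vectors
$$\cW_i=\{w\in f_i+mL\mid (w,w)=(f_i,f_i)\}.$$
For $w\in\cW_i$ and $w'\in\cW_j$ we have $(w,w')\equiv(f_i,f_j)$ modulo $m\Z$. By the choice of $m$,
\begin{equation}\label{eq:angles}
(w,w')=(f_i,f_j)\quad\text{whenever $w^\perp$ and $w'^\perp$ meet in $\Hy^{d+1}$ or at infinity.}
\end{equation}
In particular, distinct vectors of $\cW_i$ have disjoint hyperplanes. These project to a properly embedded, totally geodesic hypersurface $Y_i\subset N$, which is co-oriented by the vectors $w$. The $Y_i$ cross like the coordinate hyperplanes of $V$. They are permuted by $\Sigma$ and preserved by $\iota$, together with their co-orientations.

\begin{defn}
An index $i$ is \emph{missing} at a cusp of $N$ if $Y_i$ does not enter that cusp. The cusp is \emph{full} if no index is missing.
\end{defn}

\begin{lemma}\label{lem:full}
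The manifold $N$ has exactly two full cusps. They correspond to $\xi$ and $\eta$, and are exchanged by $\iota$. Each has section $V/m\Lambda$, with the standard action of $\Sigma$, and $Y_i$ meets it in the subtorus $y_i\in m\Z$.
\end{lemma}

\begin{proof}
Let $u\in L$ be a primitive isotropic vector in the positive light cone, orthogonal to some $w_i\in\cW_i$ for every $i$. By \eqref{eq:angles}, the assignment $f_i\mapsto w_i$ defines an isometric embedding $\alpha\colon\Lambda^*\to L^*$. Since $\alpha(e_i)\in e_i+mL$, we have $\alpha(\Lambda)\subset L$. The orthogonal projection of $x\in L$ to the span of the $w_i$ is $\sum(x,w_i)\alpha(e_i)$, which lies in $\alpha(\Lambda)$. Therefore $L=\alpha(\Lambda)\oplus U'$. Comparing determinants, $U'$ is even and unimodular of signature $(1,1)$, and it contains $u$. So there is an isometry $U\to U'$ sending $\xi$ to $u$. Together with $\alpha$ it gives an element of $\Gamma^\sharp$, and by Lemma \ref{lem:torsion} we get $u\in\Gamma\xi\cup\Gamma\eta$. The two orbits are distinct modulo $2$, and both cusps are full.

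A horosphere at $\xi$ is identified with $V$ by $y\mapsto\eta+y+\big(\frac12(y,y)+c\big)\xi$, for a constant $c>0$. By \eqref{eq:angles}, the vectors of $\cW_i$ orthogonal to $\xi$ are the $f_i+jm\xi$ with $j\in\Z$. They give the hyperplanes $y_i=jm$. An element of $\Gamma$ fixing $\xi$ preserves these co-oriented families, so it is a translation by a vector of $m\Lambda$. Conversely, the translation by $x\in m\Lambda$ sends $f_i$ to $f_i+(f_i,x)\xi$ and $\eta$ to $\eta+x+\frac12(x,x)\xi$, so it lies in $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:reflection}
Let $a=(i\,j)\in\Sigma$, with $i,j$ in the same block. Near each point of $Y_i\cap Y_j$, the isometry $a$ of $N$ is the reflection exchanging the co-oriented hypersurfaces $Y_i$ and $Y_j$.
\end{lemma}

\begin{proof}
Set $\beta=f_i-f_j$. In a block $V_q$ we have $e_i-e_j=c\beta$ with $c=2q$, and $a$ is the reflection $x\mapsto x-c(x,\beta)\beta$. Suppose that $w\in\cW_i$ and $w'\in\cW_j$ have intersecting hyperplanes, and set $\beta'=w-w'\in\beta+mL$. By \eqref{eq:angles}, the map $a'\colon x\mapsto x-c(x,\beta')\beta'$ is the reflection exchanging $w$ and $w'$. It preserves $L$, because $\beta'\in L^*$ and $c\beta'\in L$. For $x\in L^*$ we have
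$$a'x-ax=-(x,\beta'-\beta)\,c\beta'-(x,c\beta)(\beta'-\beta)\in mL .$$
Hence $a^{-1}a'\in\Gamma$, that is, $a$ and $a'$ induce the same isometry of $N$.
\end{proof}

\subsection{The hyperbolic tiles $X_n$}\label{sec:hyptile}

Cutting $N$ along $Y_1,\dots,Y_d$, we get a hyperbolic manifold with corners $X$. Let $F_i^0$ and $F_i^1$ be the disjoint parts of its boundary lying on the positive and on the negative side of $Y_i$. We now stack copies of $X$ in a cubical array.

\begin{defn}
For $n\ge1$, the tile $X_n$ is obtained from $X\times\{0,\dots,n-1\}^d$ by gluing $F_i^1\times\{z\}$ to $F_i^0\times\{z+e_i\}$ as in $N$, for all $i$ and all $z$ with $z_i<n-1$. We call $z=(z_1,\dots,z_d)$ the \emph{position} of the copy $X\times\{z\}$.
\end{defn}

We match the unglued copies of $F_i^0$ with the facet $y_i=0$ of $\Pi$, and the unglued copies of $F_i^1$ with the facet $y_i=1$. For $x\in X_n$, let $\varphi(x)$ be the intersection of the facets of $\Pi$ matched with the boundary parts containing $x$. If $x$ is an interior point, $\varphi(x)=\Pi$. The group $\Sigma$ acts on $X_n$ by $a(x,z)=(ax,az)$, and $\iota$ acts by $(x,z)\mapsto(\iota x,z)$. These actions commute, and $\varphi(ax)=a\varphi(x)$ and $\varphi(\iota x)=\varphi(x)$.

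\begin{prop}\label{prop:tile}
The following hold.
\begin{enumerate}
\item Let $x\in X_n$, let $\varphi=\varphi(x)$ have codimension $c$, and let $C_\varphi$ be its normal cone in $\Pi$. The tangent cone of $X_n$ at $x$ is $\R^{d+1-c}\times C_\varphi$. The group $W_\varphi\cap\Sigma$ fixes $x$, and acts trivially on the first factor and as in $V$ on the second.
\item The full cusps of $N$ give exactly two cusps of $X_n$, exchanged by $\iota$. Up to scaling, the section of each is $\Pi$, compatibly with $\varphi$ and with the action of $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
The tangent cone is given by \eqref{eq:angles}. By Lemma \ref{lem:tiling}(3), the group $W_\varphi\cap\Sigma$ is generated by transpositions $(i\,j)$ such that $x$ lies on the same side of $Y_i$ and of $Y_j$, in a position with $z_i=z_j$. By Lemma \ref{lem:reflection}, each of them fixes $x$ and acts as the reflection exchanging the two facets. This proves (1). By Lemma \ref{lem:full}, each full cusp of $N$ is cut into the single parallelepiped $m\Pi$, and its copies are stacked into $nm\Pi$. This proves (2).
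\end{proof}

\section{The manifolds}\label{sec:manifolds}

We glue the tiles in Section \ref{sec:glue} and count the resulting cusps in Section \ref{sec:count}. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:end}.

\subsection{Defining the manifolds}\label{sec:glue}

Let $B=V/\pi$ be as in Lemma \ref{lem:tiling}(1), and let $\chi\colon\pi\to\Z/2$ be a homomorphism. We denote by $B_\chi\in\cF_d$ the associated double cover, so $B_\chi=2B$ if $\chi$ is trivial.

\begin{defn}
Let $\widetilde M_n$ be the quotient of $\cC\times X_n$ by the equivalence relation
$$(g,x)\sim(gwa,a^{-1}x),\qquad w\in W_{\varphi(x)},\ a\in\Sigma .$$
We let $\pi$ act on it by $\gamma[g,x]=[\gamma g,\iota^{\chi(\gamma)}x]$, and set $M_n=\widetilde M_n/\pi$.
\end{defn}

\begin{prop}\label{prop:manifold}
The space $M_n$ is a complete, finite-volume hyperbolic $(d+1)$-manifold.
\end{prop}

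\begin{proof}
Let $D$ be a small ball around $x\in X_n$, and let $\varphi=\varphi(x)$. The image of $W_\varphi\times D$ is a neighbourhood of $[1,x]$ in $\widetilde M_n$. For $x'\in D$ we have $W_{\varphi(x')}\subset W_\varphi$, so the identifications inside $W_\varphi\times D$ only involve elements $a\in W_\varphi\cap\Sigma$. By Proposition \ref{prop:tile}(1), in normal coordinates they are trivial on the factor $\R^{d+1-c}$, while on $W_\varphi\times C_\varphi$ they are those of the Euclidean tiling around $\varphi$. By Lemma \ref{lem:tiling}(2), the copies of $C_\varphi$ fill the normal space of $\varphi$ exactly once. So our neighbourhood is a ball of $\Hy^{d+1}$, and $\widetilde M_n$ is locally isometric to $\Hy^{d+1}$.

The action of $\pi$ is properly discontinuous, since each tile meets finitely many others. An element fixing $[g,x]$ preserves the compact face $g\varphi(x)\subset V$, so it is trivial because $\pi$ acts freely on $V$. Hence $M_n$ is a manifold, made of finitely many copies of $X_n$.

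Choose disjoint cusp neighbourhoods in $N$ whose union is invariant under $\Sigma$ and $\iota$. All our identifications match their horospherical boundaries. Thus $M_n$ is the union of a compact set and of finitely many cusps with closed flat sections.
\end{proof}

\subsection{The cusps}\label{sec:count}

We cannot tell the types of most cusps of $M_n$, but we control their multiplicities.

\begin{prop}\label{prop:count}
If $d!$ divides $n$, then $\partial M_n-B_\chi\in\frac n{d!}\,\cF_d$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:tile}(2) and Lemma \ref{lem:tiling}(2), the sections of the full cusps assemble in $\widetilde M_n$ into two copies of $V$. An element $\gamma\in\pi$ acts on them as on $V$, and exchanges them when $\chi(\gamma)\ne0$. So they contribute exactly $B_\chi$ to $\partial M_n$.

Let $E\subset M_n$ be the union of the sections of the remaining cusps. A point of $E$ is represented by a triple $(g,x,z)$, where $z$ is a position and $x\in X$ comes from a cusp of $N$ which is not full. Let $\mu(x)\ne\emptyset$ be the set of indices missing at that cusp. Define
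$$\theta(g,x,z)=(g,x,z'),\qquad z_i'=\begin{cases}z_i+1 \bmod n&\text{if } i\in\mu(x),\\ z_i&\text{otherwise.}\end{cases}$$
For $i\in\mu(x)$, the point $x$ lies neither in $F_i^0$ nor in $F_i^1$. Therefore $\theta$ respects the gluings inside $X_n$ and does not change the face $\varphi$. It commutes with $\iota$. It also commutes with $\Sigma$, which permutes the missing indices and the coordinates of $z$ in the same way. Hence $\theta$ defines an isometric action of $\Z/n$ on $E$.

Consider now the multiset $\{z_i\mid i\in\mu(x)\}$ of elements of $\Z/n$. It is non-empty and has at most $d$ elements. None of the identifications changes it, so it is constant on each component of $E$. On the other hand, $\theta$ translates it by $1$. If a subgroup of $\Z/n$ preserves a component, the multiset is a union of cosets of that subgroup, whose order is then at most $d$. So the size of each orbit of components is divisible by $n/d!$. Components in the same orbit have the same type, and the statement follows.
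\end{proof}

\begin{cor}\label{cor:pgroup}
Let $B$ be a closed flat $d$-manifold whose holonomy is a $p$-group. Then $2[B]=0$, and every double cover of $B$ is null-cobordant.
\end{cor}

\begin{proof}
By Propositions \ref{prop:manifold} and \ref{prop:count}, the class $[B_\chi]$ is divisible in $\Omega_d$ by every positive integer. Since $\Omega_d$ is finitely generated, $[B_\chi]=0$ for every $\chi$.
\end{proof}

\subsection{Conclusion}\label{sec:end}

It remains to combine Corollary \ref{cor:pgroup} with Proposition \ref{prop:dress}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a finite quotient $G$ of $\pi_1(B)$ through which both the holonomy and the monodromy of $B'\to B$ factor. For every $p$-subgroup $Q\le G$, the holonomy of $B_{G/Q}$ is a $p$-group, so $2[B_{G/Q}]=0$ by Corollary \ref{cor:pgroup}. Proposition \ref{prop:dress}, with $Z$ a point, shows that $2[B]$ vanishes in $\Omega_d\otimes\Z_{(p)}$ for every prime $p$. Hence $2[B]=0$. As $B$ is arbitrary, $\Omega_d$ is a vector space over $\Z/2$.

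Now take $p=2$, and let $S$ be a Sylow $2$-subgroup of $G$. If a $2$-subgroup $Q$ is not Sylow, it has index $2$ in another $2$-subgroup $Q'$. Then $B_{G/Q}$ is a double cover of $B_{G/Q'}$, so it is null-cobordant by Corollary \ref{cor:pgroup}. For a finite $G$-set $Z$, Proposition \ref{prop:dress} thus gives $[B_Z]=a_S[B_{G/S}]$. The formula for $|Z|$ gives $a_S\equiv|Z|$ modulo $2$. Taking for $Z$ a point and then a fibre of $B'\to B$, we obtain $[B]=[B_{G/S}]$ and $[B']=k[B_{G/S}]=k[B]$.
\end{proof}

We recall Vasquez' theorem \cite{Va}. For every finite group $S$ there is an integer $n(S)$ with the following property: if $\pi$ is a Bieberbach group with holonomy $S$, its translation lattice contains a subgroup $T_0\lhd\pi$ such that $\pi/T_0$ is a Bieberbach group of dimension at most $n(S)$.

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first assertion and case (1) are instances of Theorem \ref{thm:main}. So we may assume that $\pi=\pi_1(B)$ has holonomy $S$. Let $T$ be its translation lattice.

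In cases (2) and (3) it suffices to find $0\ne T_0\le T$, normal in $\pi$, with $\pi/T_0$ torsion-free. Indeed, the crystallographic group generated by $\pi$ and $\frac12T_0$ is then an extension of $\pi/T_0$ by $\frac12T_0$. It is therefore torsion-free, it contains $\pi$ with even index, and case (1) applies.

If $d>n(S)$, Vasquez' theorem provides $T_0$. If $S$ is trivial, take $T_0=T$. Otherwise $S$ has a unique involution $h$, and we take $T_0=\{t\in T\mid ht=-t\}$. Suppose that $\gamma\in\pi$ has prime order in $\pi/T_0$. Since $T/T_0$ is torsion-free, $\gamma$ has linear part $h$, and $\gamma^2\in T_0$. But $\gamma^2$ is fixed by $h$, so $\gamma^2=1$, which is impossible.

The last assertion follows from case (3), because there are finitely many flat manifolds in each dimension.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHW} N. Bergeron, F. Haglund, D. T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011), 431--448.

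\bibitem{CD} R. M. Charney, M. W. Davis, \emph{Strict hyperbolization}, Topology 34 (1995), 329--350.

\bibitem{CR} J. G. Chen, E. Rizzi, \emph{Cusp-transitive 4-manifolds with every cusp section}, arXiv:2408.05080.

\bibitem{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{Dr} A. Dress, \emph{A characterisation of solvable groups}, Math. Z. 110 (1969), 213--217.

\bibitem{FH} F. T. Farrell, W. C. Hsiang, \emph{The topological-Euclidean space form problem}, Invent. Math. 45 (1978), 181--192.

\bibitem{FZ} F. T. Farrell, S. Zdravkovska, \emph{Do almost flat manifolds bound?}, Michigan Math. J. 30 (1983), 199--208.

\bibitem{HR} G. C. Hamrick, D. C. Royster, \emph{Flat Riemannian manifolds are boundaries}, Invent. Math. 66 (1982), 405--413.

\bibitem{HH} F. Han, R. Huang, K. Liu, C. Qian, Z. Tang, X. Wan, \emph{Almost flat manifolds bound}, arXiv:2612.27066.

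\bibitem{Hr} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010), 1807--1856.

\bibitem{KM} A. Kolpakov, B. Martelli, \emph{Hyperbolic four-manifolds with one cusp}, Geom. Funct. Anal. 23 (2013), 1903--1933.

\bibitem{KRS} A. Kolpakov, A. W. Reid, L. Slavich, \emph{Embedding arithmetic hyperbolic manifolds}, Math. Res. Lett. 25 (2018), 1305--1328.

\bibitem{KS} A. Kolpakov, L. Slavich, \emph{Hyperbolic 4-manifolds, colourings and mutations}, Proc. Lond. Math. Soc. 113 (2016), 163--184.

\bibitem{LR} D. D. Long, A. W. Reid, \emph{On the geometric boundaries of hyperbolic 4-manifolds}, Geom. Topol. 4 (2000), 171--178.

\bibitem{LR2} D. D. Long, A. W. Reid, \emph{All flat manifolds are cusps of hyperbolic orbifolds}, Algebr. Geom. Topol. 2 (2002), 285--296.

\bibitem{MS} D. McCoy, C. Sell, \emph{Cusp types of arithmetic hyperbolic manifolds}, arXiv:2410.10707.

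\bibitem{McR} D. B. McReynolds, \emph{Controlling manifold covers of orbifolds}, Math. Res. Lett. 16 (2009), 651--662.

\bibitem{Mi} J. J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976), 235--247.

\bibitem{MM} A. Minasyan, L. Mineh, \emph{Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups}, arXiv:2207.03362.

\bibitem{Ri} E. Rizzi, \emph{Some cusp-transitive hyperbolic 4-manifolds}, arXiv:2402.13209.

\bibitem{Se} J.-P. Serre, \emph{Bounds for the orders of the finite subgroups of $G(k)$}, in: Group representation theory, EPFL Press, 2007, 405--450.

\bibitem{St} M. Stover, \emph{On the number of ends of rank one locally symmetric spaces}, Geom. Topol. 17 (2013), 905--924.

\bibitem{Va} A. T. Vasquez, \emph{Flat Riemannian manifolds}, J. Differential Geom. 4 (1970), 367--382.

\bibitem{WZ} H. Wilton, P. Zalesskii, \emph{Profinite detection of 3-manifold decompositions}, Compos. Math. 155 (2019), 246--259.

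\bibitem{Yo} T. Yoshida, \emph{Idempotents of Burnside rings and Dress induction theorem}, J. Algebra 80 (1983), 90--105.

\end{thebibliography}

\end{document}
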